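\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[One-relator algebras are universal]
{Algebras defined by one noncommutative polynomial \\ are universal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The algebras generated by the pseudo-roots of a generic noncommutative
polynomial with one-sided coefficients have explicit normal forms and linear
resolutions. Whether normal forms can be computed modulo an arbitrary
noncommutative polynomial is the classical word problem for one-relator
associative algebras. We show that every finitely presented algebra embeds in
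an algebra with two generators and one relation. It follows that, over every
field, the word problem for one-relator algebras is undecidable, and that these
algebras need not be coherent or have resolutions of finite type.
\end{abstract}

\maketitle

\section{Introduction}

This note is about the algebra defined by a single noncommutative polynomial
equation. For the equation $x^n+a_1x^{n-1}+\dots+a_n=0$, Gelfand, Retakh, and
Wilson~\cite{grw} introduced the algebra $Q_n$ generated by all its roots and
pseudo-roots (see the survey~\cite{re}). This algebra has an explicit Groebner
basis, and it is Koszul of global dimension $n$~\cite{pi,sw}. Here all the
coefficients stand to the left of the unknown. If they may stand anywhere, then
the algebra generated by the coefficients and just one root is already an
arbitrary \emph{one-relator algebra} $k\la X\ra/(f)$. We ask the same two
questions about it. Can one compute normal forms of its elements? Do its modules
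have small resolutions?

The first question is the word problem for one-relator associative algebras.
It is a long-standing problem of combinatorial ring theory, see~\cite{bk,ks}.
The answer is positive for one-relator groups (Magnus~\cite{ma}) and for
one-relator Lie algebras (Shirshov~\cite{sh}). For associative algebras it is
positive if $f$ is homogeneous, if the leading monomial of $f$ does not overlap
itself, and in some further cases~\cite{ge}. With three relations the problem
is undecidable~\cite{mat}.

As to the second question, the homology of a one-relator algebra is known when
$f$ is homogeneous~\cite{ba,di}, and an algebra with one homogeneous quadratic
relation is graded coherent~\cite{pi2}. One-relator groups and monoids have
resolutions of finite type~\cite{ly,gs}. In characteristic zero, one-relator
algebras also satisfy the Freiheitssatz~\cite{ml}.

These results suggest that one-relator algebras form a restricted class. We
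show that they contain all finitely presented algebras. Below, $k$ is any
nonzero commutative ring, algebras are associative and unital, and a subalgebra
is allowed to have its own unit.

\begin{theorem}
\label{main}
Every finitely presented $k$--algebra $B$ is isomorphic to a subalgebra of a
one-relator algebra $A=k\la a,b\ra/(f)$. The polynomial $f$ and the embedding
are given by explicit formulas in terms of a presentation of $B$. If there is a
unital homomorphism $B\to k$, then the embedding can be chosen unital.
\end{theorem}

This answers the first question.

\begin{cor}
\label{c-word}
There is a polynomial $f\in\Z\la a,b\ra$ such that, for every $k$, the word
problem in $k\la a,b\ra/(f)$ is undecidable: no algorithm determines whether a
given $g\in \Z\la a,b\ra$ is zero in this algebra.
\end{cor}

The construction also carries the homology of $B$ into that of $A$. This
answers the second question.

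\begin{cor}
\label{c-hom}
Over every field $k$ there are an algebra $A=k\la a,b\ra/(f)$ and a
finite-dimensional right $A$--module $M$ such that $\Ext^3_A(M,M)$ is
infinite-dimensional. Thus $M$ has no resolution by finitely generated free
modules, and $A$ is not right coherent.
\end{cor}

We also obtain a form of Higman's embedding theorem with one relation.

\begin{cor}
\label{c-hig}
A finitely generated algebra over a prime field $k$ embeds in an algebra of the
form $k\la a,b\ra/(f)$ if and only if it has a recursively enumerable set of
defining relations.
\end{cor}

The closest earlier result known to us is Gray's theorem that the word problem
for one-relator \emph{inverse monoids} is undecidable~\cite{gr}. As in his
proof, an idempotent turns a membership problem into a word problem. The
constructions are otherwise different.

The idea of the proof is as follows. By interpolation, a single relation can
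impose a separate condition on each of finitely many eigenspaces of the element
$ab$. We need several conditions on the \emph{same} eigenspace. So we require
that $a$ send an eigenvector $m$ to a sum $m'+m''$ of two eigenvectors, and that
$m'b$ be a sum of eigenvectors with eigenvalues different from that of $m$.
Since $m'b+m''b=m\,ab$ is a nonzero multiple of $m$, the vector $m$ can be
recovered from $m''$. The component $m'$ is then used to define the action of
the generators of $B$, and the copy $m''$ is used to impose its relations.
Finally, a right factor of $f$ provides an eigenvector inside $A$ itself.

\section{Universality}

All modules are right modules, so a product of operators is applied from left
to right. Let us fix a presentation
$$
   B=k\la x_1,\dots,x_n\ra/(r_1,\dots,r_q).
$$
Adding a generator, a relation and, if necessary, the zero relation, we may
assume that
\begin{equation}
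\label{e-norm}
   r_1=x_1-1 \quad\text{and}\quad q\ge 2 .
\end{equation}
Put $s=q+n$, $F=k\la a,b\ra$, and $t=ab\in F$.

\subsection{The polynomial $f$}

The ring $k$ may have too few elements to serve as eigenvalues, so we use
comaximal polynomials instead. For $0\le i\le s$, define polynomials in $t$ by
$$
   p_0=1+t,\qquad p_i=1+t\,p_0\cdots p_{i-1},\qquad
   \theta_i=-\prod_{j\ne i}p_j,\qquad \pi_i=t\,\theta_i ,
$$
where $j$ runs over $\{0,\dots,s\}\setminus\{i\}$. The polynomial $p_i$ is monic
of degree $2^i$. Modulo $p_i$ we have $p_j\equiv1$ for $j>i$, and
$t\,p_0\cdots p_{i-1}\equiv-1$. Hence the $p_i$ are pairwise comaximal in $k[t]$,
and $\pi_i\equiv 1 \pmod{p_i}$.

For an $F$--module $M$, put
$$
   M_i=\{m\in M \mid m p_i=0\},\qquad 0\le i\le s .
$$
These are $k[t]$--submodules of $M$. The congruences above and the Chinese
remainder theorem give the following facts, which will be used without further
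comment.
\begin{itemize}
\item The sum of the $M_i$ is direct, and for every set $I$ of indices the
kernel of $\prod_{i\in I}p_i$ on $M$ is $\bigoplus_{i\in I}M_i$.
\item The element $\pi_i$ acts on $M_i$ as the identity.
\item For $j\ne i$, both $\theta_j$ and $\pi_j$ annihilate $M_i$, while $p_j$
acts on $M_i$ bijectively. If $j>i$, then $p_j$ acts on $M_i$ as the identity.
\end{itemize}

Consider the following elements of $F$:
\begin{align*}
   X_l&=(a\pi_0)(b\pi_{q+l})(b\pi_1), && 1\le l\le n,\\
   T_j&=(a\pi_2)(a\pi_3)\cdots(a\pi_j), && 1\le j\le q,\\
   S_j&=(b\theta_{j-1})\cdots(b\theta_2)(b\theta_1), && 1\le j\le q,
\end{align*}
where $T_1=S_1=1$. For $w\in k\la x_1,\dots,x_n\ra$ we write $w(X)$ for
$w(X_1,\dots,X_n)$. Next, put
\begin{align*}
   h_0&=b\,p_{q+1}\cdots p_{s},\\
   h_i&=a\,p_{i+1}, && 1\le i<q,\\
   h_q&=S_q\sum_{j=1}^q r_j(X)\,T_j,\\
   h_i&=b\,p_1, && q<i\le s .
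\end{align*}
Our algebra is $A=F/(f)$, where
\begin{equation}
\label{e-f}
   f=h\,p_0,\qquad h=\sum_{i=0}^s\pi_i h_i .
\end{equation}
Observe that in every $F$--module
\begin{equation}
\label{e-loc}
   mh=mh_i \quad\text{and}\quad mf=mh_ip_0 \qquad\text{for all } m\in M_i .
\end{equation}

\subsection{From $A$--modules to $B$--modules}

\begin{prop}
\label{p-down}
Let $M$ be an $F$--module such that $M_if=0$ for all $i$, for example, an
$A$--module. Then the elements $X_1,\dots,X_n$ preserve $M_1$, and
$M_1r_j(X)=0$ for $1\le j\le q$. Thus $M_1$ is a $B$--module, with $x_l$
acting as $X_l$.
\end{prop}

\begin{proof}
By~\eqref{e-loc}, we have $M_ih_ip_0=0$ for all $i$. For $i\ne q$ this means
that
\begin{align}
\label{e-0}
   M_0\,b&\subset M_0\oplus M_{q+1}\oplus\dots\oplus M_s,\\
\label{e-a}
   M_i\,a&\subset M_0\oplus M_{i+1} \qquad (1\le i<q),\\
\label{e-b}
   M_i\,b&\subset M_0\oplus M_1 \qquad\quad (q<i\le s).
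\end{align}
Therefore the three factors of $X_l$ map $M_1$ to $M_0$, $M_0$ to $M_{q+l}$, and
$M_{q+l}$ to $M_1$, respectively. So $X_l$ preserves $M_1$.

Let $1\le i<q$ and $m\in M_i$. By~\eqref{e-a}, we have $ma=m'+m''$, where
$m'\in M_0$ and $m''=ma\pi_{i+1}\in M_{i+1}$. The index $i$ does not occur on the
right side of~\eqref{e-0}, so $m'b\theta_i=0$. Hence
$$
   m(a\pi_{i+1})(b\theta_i)=(m'+m'')b\theta_i=m\,t\,\theta_i=m\pi_i=m .
$$
By induction on $j$, it follows that
\begin{equation}
\label{e-ret}
   mT_j\in M_j \quad\text{and}\quad mT_jS_j=m
   \qquad\text{for all } m\in M_1,\ 1\le j\le q .
\end{equation}

Now take $m\in M_1$, and apply the remaining condition $M_qh_qp_0=0$ to the
element $mT_q\in M_q$. We obtain
$$
   0=mT_qS_q\sum_{j=1}^q r_j(X)T_j\,p_0=\sum_{j=1}^q m\,r_j(X)T_j\,p_0 .
$$
Since $m\,r_j(X)\in M_1$, the $j$--th summand lies in $M_j$. So every summand is
zero. The element $p_0$ acts injectively on $M_j$, and $T_j$ acts injectively
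on $M_1$ by~\eqref{e-ret}. Therefore $m\,r_j(X)=0$ for all $j$.
\end{proof}

The functor $M\mapsto M_1$ turns out to be given by an idempotent of $A$. This
is the purpose of the right factor $p_0$ in~\eqref{e-f}. Put
$$
   e=h\,(b\pi_{q+1})(b\pi_1).
$$
We denote elements of $F$ and their images in $A$ by the same letters.

\begin{prop}
\label{p-idem}
The element $e$ is an idempotent in $A$, and the formula
$$
   \iota(w)=e\,w(X)
$$
defines a homomorphism of algebras $\iota:B\to eAe$ with $\iota(1)=e$. For every
$A$--module $M$ we have $Me=M_1$, and
\begin{equation}
\label{e-act}
   m\,\iota(w)=m\,w(X)\qquad\text{for all } m\in M_1,\ w\in B .
\end{equation}
\end{prop}

\begin{proof}
Let $M$ be an $A$--module and $m\in M_1$. By~\eqref{e-a}, the element $ma$ lies
in $M_0\oplus M_2$. On this sum both $p_2$ and $\pi_0$ act as the projection
onto $M_0$. So~\eqref{e-loc} gives $mh=map_2=ma\pi_0$. By~\eqref{e-norm} and
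Proposition~\ref{p-down}, we get
\begin{equation}
\label{e-id}
   me=mX_1=m\qquad\text{for all } m\in M_1 .
\end{equation}

Now consider the regular module $R=A_A$. The defining relation $hp_0=0$ says that
$h\in R_0$. By~\eqref{e-0} and~\eqref{e-b}, this implies $e\in R_1$, that is,
$ep_1=0$. Hence $Me\subset M_1$ for every $A$--module $M$. Together
with~\eqref{e-id}, this gives $Me=M_1$ and $e^2=e$.

By Proposition~\ref{p-down} for the module $R$, the element $e\,w(X)$ lies in
$R_1$ and depends only on the image of $w$ in $B$. So $\iota$ is a well-defined
$k$--linear map. By~\eqref{e-id}, we have $\iota(w)e=\iota(w)$. Therefore
$\iota(w)\in eAe$ and
$$
   \iota(w)\iota(w')=\iota(w)\,e\,w'(X)=e\,w(X)w'(X)=\iota(ww').
$$
Finally, \eqref{e-act} follows from~\eqref{e-id}.
\end{proof}

\subsection{From $B$--modules to $A$--modules}

To see that $\iota$ is injective, we have to construct sufficiently many
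$A$--modules. Put $D=2^s$.

\begin{prop}
\label{p-up}
There is an exact functor $\Phi$ from $B$--modules to $A$--modules with the
following properties.

(a) As a $k$--module, $\Phi(N)$ is a finite direct sum of copies of $N$.

(b) The $B$--module $\Phi(N)_1$ is naturally isomorphic to $N^D$.
\end{prop}

\begin{proof}
The degree of $p_i$ divides $D$. So there is an integer $D\times D$ matrix $Y_i$
with $p_i(Y_i)=0$, namely a block diagonal sum of companion matrices. Let $N$ be
a $B$--module, and let $L=N^D$ be the module of rows. The matrices $Y_i$ act on
$L$ on the right. Put $J=\{0\}\cup\{q,q+1,\dots,s\}$ and
$$
   \Phi(N)=\bigoplus_{i=0}^s L_i\ \oplus\ \bigoplus_{i\in J}L'_i ,
$$
where all $L_i$ and $L'_i$ are copies of $L$. For $m\in L$, denote its copies by
$[m]_i$ and $[m]'_i$. Let $a$ act by the formulas
\begin{align*}
   [m]_1\,a&=[m]_0+[m]_2,\\
   [m]_i\,a&=[m]_{i+1}, && 2\le i<q,\\
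   [m]_i\,a&=[m]'_i, && i\in J,\\
   [m]'_i\,a&=0, && i\in J,
\end{align*}
and let $b$ act by the formulas
\begin{align*}
   [m]_0\,b&=[m]_{q+1}+\dots+[m]_s,\\
   [m]_1\,b&=0,\\
   [m]_2\,b&=[mY_1]_1-[m]_{q+1}-\dots-[m]_s,\\
   [m]_{i+1}\,b&=[mY_i]_i, && 2\le i<q,\\
   [m]_{q+l}\,b&=[mx_l]_1, && 1\le l\le n,\\
   [m]'_i\,b&=[mY_i]_i, && i\in J .
\end{align*}
This defines an exact functor to $F$--modules which satisfies~(a).

Composing the two actions in each of the cases $i=1$, $2\le i<q$, and $i\in J$,
we find that
$$
   [m]_i\,t=[mY_i]_i\quad(0\le i\le s),\qquad [m]'_i\,t=0\quad(i\in J).
$$
Since the $p_i$ are pairwise comaximal and have constant term $1$, it follows
that $\Phi(N)_i=L_i$ for all $i$. The three factors of $X_l$ now act on $L_1$ as
$$
   [m]_1\mapsto[m]_0\mapsto[m]_{q+l}\mapsto[mx_l]_1 .
$$
Hence
\begin{equation}
\label{e-model}
   [m]_1\,w(X)=[mw]_1\qquad\text{for all } w\in k\la x_1,\dots,x_n\ra .
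\end{equation}
This will give~(b) once we show that $f$ annihilates $\Phi(N)$.

Every $\pi_j$ is divisible by $t$, so $L'_ih=0$ and $L'_if=0$. By~\eqref{e-loc},
it remains to check that $L_ih_ip_0=0$ for all $i$. For $i\ne q$ this amounts to
the inclusions \eqref{e-0}--\eqref{e-b}, which are visible in the defining
formulas. Let $i=q$. The sum $L_0\oplus\dots\oplus L_s$ is preserved by $b$ and
by $t$, and $\theta_1$ maps it into $L_1$. Therefore $L_qS_q\subset L_1$.
By~\eqref{e-model}, all the elements $r_j(X)$ annihilate $L_1$. So $L_qh_q=0$.
\end{proof}

\subsection{Algebra $B$ embeds in $A$}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that $\iota(w)=0$. Apply~\eqref{e-act} and~\eqref{e-model} to the
$A$--module $\Phi(B)$ and the row $m=(1,0,\dots,0)\in B^D$. We get
$$
   0=[m]_1\,\iota(w)=[mw]_1 ,
$$
so $w=0$ in $B$. Thus $\iota$ is an embedding. If $\chi:B\to k$ is a unital
homomorphism, then $w\mapsto\iota(w)+\chi(w)(1-e)$ is a unital embedding
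of $B$ in $A$.
\end{proof}

In particular, every finitely presented group embeds in the group of units of a
one-relator algebra.

\section{Consequences}

\subsection{Algorithmic problems}

\begin{proof}[Proof of Corollary~\ref{c-word}]
By the theorem of Markov and Post, there is a finitely presented monoid $G$ with
undecidable word problem (see~\cite{mat} for an example). Let $B=kG$ be its monoid
algebra. Its defining relations are differences of words. So $f$, $e$, and the
$X_l$ have integer coefficients and do not depend on $k$. Since $G$ embeds in $B$
and $\iota$ is injective, two words $w$ and $w'$ are equal in $G$ if and only if
the polynomial
$$
   g=e\,\bigl(w(X)-w'(X)\bigr)\in\Z\la a,b\ra
$$
is zero in $A$. This polynomial is computable from $w$ and $w'$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c-hig}]
The elements of the ideal $(f)$ can be enumerated. Hence so can the relations
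among any finitely many elements of $k\la a,b\ra/(f)$. Conversely,
Belyaev~\cite{be} proved that a finitely generated algebra over a prime field
with a recursively enumerable set of defining relations embeds in a finitely
presented algebra. It remains to apply Theorem~\ref{main}.
\end{proof}

Even when a one-relator algebra has a Groebner basis consisting of a single
element, linear equations over it may be undecidable.

\begin{cor}
\label{c-div}
Over every field $k$ there are a one-relator algebra $A'=k\la a,b,c\ra/(f')$,
for which $\{f'\}$ is a Groebner basis, and an element $p\in A'$ with the
following property. No algorithm determines, for a given $g\in\Z\la a,b\ra$,
whether the equation $p\,\xi=g$ has a solution $\xi\in A'$.
\end{cor}

\begin{proof}
Take $B=kG$ as above, and put $f'=p_0\cdots p_s\,c-f$ and $p=p_1$. Give $c$ a
sufficiently large weight, and order the monomials first by weight and then
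lexicographically. The leading monomial of $f'$ then has the form $(ab)^dc$. It
does not overlap itself, so $\{f'\}$ is a Groebner basis by the Diamond lemma.

We claim that $w(X)\in p_1A'$ if and only if $w=0$ in $B$. In the module
$M=A'/p_1A'$ we have $M_if=M_i\,p_0\cdots p_s\,c=0$ for all $i$, and the class
of $1$ lies in $M_1$. So if $w=0$ in $B$, then $w(X)\in p_1A'$ by
Proposition~\ref{p-down}. Conversely, $\Phi(B)$ is an $A'$--module with $c$ acting
as zero. If $w(X)\in p_1A'$, then $w(X)$ annihilates $\Phi(B)_1$, and $w=0$ in
$B$ by~\eqref{e-model}. This proves the claim, which reduces the word problem in
$G$ to the solvability of our equation.
\end{proof}

\subsection{Homology}

From now on, $k$ is a field.

\begin{prop}
\label{p-ext}
For all $B$--modules $N,N'$ and all $i\ge0$, the functor $\Phi$ induces an
injective map
$$
   \Ext^i_B(N,N')\to\Ext^i_A(\Phi(N),\Phi(N')).
$$
In particular, the right global dimension of $A$ is at least that of $B$.
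\end{prop}

\begin{proof}
By Proposition~\ref{p-idem}, the functor $M\mapsto M_1=Me$ from $A$--modules to
$B$--modules is exact. By Proposition~\ref{p-up}, its composition with the exact
functor $\Phi$ is $N\mapsto N^D$. Hence the composite map
$$
   \Ext^i_B(N,N')\to\Ext^i_A(\Phi(N),\Phi(N'))\to\Ext^i_B(N^D,{N'}^D)
$$
sends a class to the direct sum of $D$ copies of it. This map is injective.
\end{proof}

These maps respect Yoneda products. So the Yoneda algebra of every finitely
presented connected graded algebra embeds in the Yoneda algebra of a
finite-dimensional module over a one-relator algebra. By~\cite{pi,sw}, this
applies, for instance, to the quadratic dual algebras $Q_n^!$.

\begin{proof}[Proof of Corollary~\ref{c-hom}]
Consider the quadratic algebra
$$
   B=k\la u,x,y,z\ra/(xy-yx,\ ux,\ xz).
$$
It has a basis of words $w_0c_1w_1\cdots c_mw_m$, $m\ge0$. Here each $c_i$ is $u$
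or $z$, and each $w_i$ is a commutative monomial in $x,y$, which is not divisible
by $x$ if it follows $u$ or precedes $z$. Left multiplication by $u$ or by $x$
annihilates some of these words and sends the others to distinct basis words. It
follows that the right annihilator of $u$ is $xB$, and that the right annihilator
of $x$ is $K=\bigoplus_{j\ge0}y^jzB$. So we have exact sequences
$$
   0\to xB\to B\to uB\to0,\qquad 0\to K\to B\to xB\to0 .
$$
The same basis shows that $uB$ is a direct summand of the augmentation ideal
$B_+$ as a right module. Since $K\subset B_+$, we obtain
$$
   \Ext^3_B(k,k)=\Ext^2_B(B_+,k)\supset\Ext^2_B(uB,k)=\Ext^1_B(xB,k)=\Hom_B(K,k).
$$
The last space is infinite-dimensional, because every summand of $K$ maps
onto $k$.

Let $A$ be the one-relator algebra constructed from $B$, and let $M=\Phi(k)$.
This module is finite-dimensional, while $\Ext^3_A(M,M)$ is infinite-dimensional
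by Proposition~\ref{p-ext}. So $M$ has no resolution by finitely generated free
modules. A finite-dimensional module over a finitely generated algebra is
finitely presented, and over a right coherent algebra every finitely presented
module has such a resolution. Hence $A$ is not right coherent.
\end{proof}

\section{Addition}

Our polynomial $f$ is not a difference of two words, so Corollary~\ref{c-word}
says nothing about the word problem for one-relator monoids. It is also
reducible, and its factor $p_0$ is essential in Proposition~\ref{p-idem}. We do
not know whether the word problem can be undecidable for a one-relator algebra
without zero divisors. Finally, Proposition~\ref{p-ext} bounds the global
dimension of $A$ only from below, and we have not determined which finite values
it can take.

\end{document}
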